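# Parallelizable Stein manifolds are Riemann domains: an Oka principle for multi-affine differential inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the parametric h-principle, with approximation, for holomorphic solutions of multi-affine first-order inequalities $P(j^1u_1,\dots,j^1u_M)\ne0$ on a Stein manifold. The complex structure is not changed. It follows that every parallelizable Stein $n$-manifold immerses holomorphically in $\mathbb C^n$, and that locally biholomorphic maps satisfy Runge's theorem on convex sets. We also obtain the h-principle for holomorphic contact forms and the existence of holomorphic symplectic forms. Two steps of the proof resemble the discrete Herglotz recursion and the exact discrete Lagrangian of discrete contact mechanics.

## 1. Introduction

### Known results

Gunning and Narasimhan [GN] proved in 1967 that every open Riemann surface immerses holomorphically in $\mathbb C$. The higher-dimensional question is recorded in [G1, p. 70], [BN, p. 18] and [F1, Problem 1]:

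> Does every Stein manifold of dimension $n$ with trivial tangent bundle immerse holomorphically in $\mathbb C^n$?

The h-principle for holomorphic maps $X^n\to\mathbb C^q$ of maximal rank is due to Eliashberg and Gromov for $q>n$ (see [G1]) and to Forstnerič [F1] for $q<n$. For $q=n>1$, immersions were known for particular manifolds, such as the examples of Loeb and Nishimura described in [F1]. Forstnerič also asked for a Runge theorem for locally biholomorphic maps, and whether a fixed submersion can be extended by one more component [F1, Problems 2 and 3].

For holomorphic contact structures, Forstnerič [F3] proved the h-principle after shrinking $X$ to a diffeotopic Stein subdomain, which amounts to changing the complex structure. Similar results for other relations are in [FS, GS]. The h-principle on $X$ itself and Runge approximation of contact forms are left open in [F3].

To my knowledge these questions have remained open. We answer all of them affirmatively.

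### New results

Let $X$ be a Stein manifold. Put $J=\mathbb C\oplus T^*X$ and $j^1u=(u,du)$. A holomorphic function $P:J^{\oplus M}\to\mathbb C$ is **multi-affine** if, on each fibre, it is affine in each of the $M$ summands when the others are fixed. Put $\mathcal R=\{P\neq0\}$. A **formal solution** is a continuous section of $\mathcal R$. A **solution** is a map $u\in\mathcal O(X)^M$ such that $j^1u$ is a section of $\mathcal R$.

Fix a Hermitian metric on $J$. Spaces of sections carry the compact-open topology.

**Theorem A.** *Let $P$ be multi-affine, let $K\subset X$ be compact and $\mathcal O(X)$-convex, let $Q\subset\Pi\subset\mathbb R^d$ be compact, and let $\varepsilon>0$. The sets $K$ and $Q$ may be empty. Let $F_p$ be formal solutions and $u_p\in\mathcal O(X)^M$, both continuous in $p\in\Pi$, with*
$$F_p(x)=j^1u_p(x)\quad\text{for }(x,p)\in(K\times\Pi)\cup(X\times Q).$$
*Then $F$ is homotopic, through continuous families of formal solutions, to $j^1\tilde u$ for a continuous family of solutions $\tilde u_p$. The homotopy is fixed for $p\in Q$ and stays within $\varepsilon$ of $F$ on $K\times\Pi$.*

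*In particular, $j^1$ is a weak homotopy equivalence from solutions to formal solutions.*

**Corollary B.** *Let $X$ be a Stein manifold of dimension $n$.*

1. *$X$ immerses holomorphically in $\mathbb C^n$ if and only if $TX$ is trivial. Moreover, $f\mapsto df$ is a weak homotopy equivalence from such immersions to continuous complex coframes.*
2. *A locally biholomorphic map from a neighbourhood of a compact convex set $K\subset\mathbb C^n$ to $\mathbb C^n$ is a uniform limit on $K$ of locally biholomorphic maps $\mathbb C^n\to\mathbb C^n$.*
3. *Let $f:X\to\mathbb C^q$ be a holomorphic submersion. Every continuous $(1,0)$-form $\theta$ with $df_1\wedge\dots\wedge df_q\wedge\theta$ nowhere zero is homotopic, through such forms, to $dg$ for some $g\in\mathcal O(X)$.*

Suppose $\dim X=2n+1$, and let $\Lambda$ be a holomorphic line bundle. As in [F3], a *formal contact structure* consists of a continuous $\Lambda$-valued $(1,0)$-form $\alpha$ and a continuous $\Lambda$-valued $(2,0)$-form $\beta$ on $\ker\alpha$, with $\alpha\wedge\beta^n$ nowhere zero.

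**Corollary C.** *On a Stein manifold, $\alpha\mapsto(\alpha,d\alpha|_{\ker\alpha})$ is a weak homotopy equivalence from $\Lambda$-valued holomorphic contact forms to formal contact structures. In particular, a Stein threefold carries a holomorphic contact structure if and only if $c_1(X)\in2H^2(X;\mathbb Z)$.*

*Holomorphic contact forms near a compact convex set in $\mathbb C^{2n+1}$ can be approximated on that set by entire contact forms. The same holds for continuous families with compact Hausdorff parameter space.*

**Corollary D.** *On a Stein manifold $X$, every continuous nondegenerate $(2,0)$-form is homotopic, through such forms, to a holomorphic symplectic form in any prescribed class of $H^2(X;\mathbb C)$.*

### Method and credit

Anahory Simoes, Martín de Diego, Lainz Valcázar and de León [AMLL], building on [VBS], replace Herglotz's equation $\dot z=\mathcal L(\,\cdot\,,z)$ by the nested recursion $z_{k+1}=z_k+\mathcal L_d(\,\cdot\,,z_k)$. The conformal factors $1+\partial_z\mathcal L_d$ of the steps multiply. For the exact discrete Lagrangian, the factor is $\exp\int\partial_z\mathcal L$, which never vanishes.

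Two of our steps resemble this construction. In Lemma 2.1 we choose entire discrete Lagrangians whose conformal factors are exponentials. Their compositions are nondegenerate everywhere, even where the continuous flow blows up. In Section 3 we glue solutions by exact discrete steps of variable length.

These tools are combined with an explicit holomorphic corrugation (Lemma 2.2), in the spirit of Gromov's convex integration [G1]. We also need polyhedra whose faces are transverse to a given vector field (Theorem 4.2).

Approximating flows by compositions of global maps is the method of [AL, FR]. The gluing follows [F1], in the contraction form used in [O, ADGWX]. Extension across real faces appears in Oka theory in [Ku, O, ADGWX].

### Standard facts

We use Cartan's Theorems A and B, the Oka–Grauert principle, and the following results.

**(S1)** Holomorphic convexity [H, §2.7 and Chapters 4–5]. The Oka–Weil theorem holds on a compact $\mathcal O(X)$-convex set $K$. Such a set has a basis of compact $\mathcal O(X)$-convex neighbourhoods, and a basis of smoothly bounded strongly pseudoconvex Runge neighbourhoods. For every open $O\supset K$, some smooth strictly plurisubharmonic function is negative on $K$ and positive off $O$. Holomorphic and plurisubharmonic hulls agree in a Stein manifold. In a pseudoconvex Runge domain of $\mathbb C^n$ they agree with polynomial hulls.

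**(S2)** On a smoothly bounded strongly pseudoconvex domain $\Omega\Subset X$, the $\bar\partial$-equation for bounded smooth closed $(0,1)$-forms has a linear solution operator bounded in the sup norm [Ke].

**(S3)** Gromov's Oka principle [G2], [F2, Chapter 6]. Let $Z\to X$ be a holomorphic submersion onto a Stein manifold. Suppose finitely many complete vertical holomorphic vector fields span the vertical tangent bundle. Then a continuous section that is holomorphic near a compact $\mathcal O(X)$-convex set $K$ is homotopic to a holomorphic section, by a homotopy that is arbitrarily small on $K$.

## 2. Approximation near a real hyperplane

Use coordinates $(y,w)\in\mathbb C\times\mathbb C^{n-1}$. A **pair** on an open set $O$ consists of $f,h\in\mathcal O(O)$ with $f_y=e^h$. It is **approximable** on $O$ if it is a locally uniform limit there of entire pairs. Pairs compose by
$$(g,\kappa)\circ(f,h)=\big(g(f,w),\ \kappa(f,w)+h\big).$$
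Suppose $(f,h)$ is approximable on $O$, $(g,\kappa)$ is approximable on $O'$, and $(f,w)$ maps $O$ into $O'$. Composing the approximants shows that the composition is approximable on $O$. We write $\operatorname{Log}$ for the principal logarithm.

**Lemma 2.1.** *Let $\Omega\subset\mathbb C^n$ be open, with polynomials dense in $\mathcal O(\Omega)$. Let $\psi\in\mathcal O(\Omega)$ satisfy $|\psi|\le r/4$ and $|\psi_y|\le1/2$. Then $(y+\psi,\operatorname{Log}(1+\psi_y))$ is approximable on*
$$\Omega_r=\{(y,w):(y+\xi,w)\in\Omega\text{ for all }|\xi|\le r\}.$$

*Proof.* For $0\le s\le1$ put
$$\mathcal L(s,y,w)=\frac{\psi(y,w)}{1+(1-s)\psi_y(y,w)}.$$
Consider Herglotz's equation together with the equation for the logarithm of its conformal factor:
$$\dot z=\mathcal L(s,z,w),\qquad \dot H=\mathcal L_y(s,z,w),\qquad z(0)=y,\quad H(0)=0.\tag{2.1}$$
Since $|\mathcal L|\le r/2$, the solution exists up to time $1$ for $(y,w)\in\Omega_r$. The quantity $z+(1-s)\psi(z,w)$ is constant, so $z(1)=y+\psi(y,w)$. Differentiating this conservation law in $y$ gives
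$$e^{H(s)}=\frac{\partial z(s)}{\partial y}=\frac{1+\psi_y(y,w)}{1+(1-s)\psi_y(z(s),w)}.$$
Numerator and denominator stay in the right half-plane, so $H(1)=\operatorname{Log}(1+\psi_y)$.

Truncate the geometric series defining $\mathcal L$ and approximate its coefficients by polynomials. This gives polynomials in $(s,y,w)$ that converge to $\mathcal L$, with their $y$-derivatives, uniformly on compact subsets of $[0,1]\times\Omega$. By continuous dependence, it suffices to approximate $(z(1),H(1))$ for polynomial $\mathcal L$, on a compact set of initial points whose solutions exist up to time $1$.

For a step size $\epsilon=1/N$, define the entire discrete Lagrangian
$$\mathcal L_d(s,y,w)=\epsilon\mathcal L(s,0,w)+\int_0^y\big(e^{\epsilon\mathcal L_y(s,\eta,w)}-1\big)\,d\eta .$$
Then $1+\partial_y\mathcal L_d=e^{\epsilon\mathcal L_y}$, so $E_s=(y+\mathcal L_d,\ \epsilon\mathcal L_y)$ is an entire pair. Also $\mathcal L_d=\epsilon\mathcal L+O(\epsilon^2)$ on compact sets.

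The entire pair $E_{1-\epsilon}\circ\dots\circ E_\epsilon\circ E_0$ is therefore the output of a one-step scheme for (2.1) with local error $O(\epsilon^2)$. By the discrete Gronwall inequality it converges uniformly to $(z(1),H(1))$. ∎

**Lemma 2.2.** *Let $K\subset\mathbb C^n$ be compact and polynomially convex. Let $f$ be entire, with $f_y=e^h$ for a function $h$ holomorphic near $K$. Then $(f,h)$ is approximable on some neighbourhood of $K\cap\{\operatorname{Re}y=0\}$.*

*Proof.* Choose polynomially convex compact sets $K_1,K_2$ in the domain of $h$, with $K\subset\operatorname{int}K_1$ and $K_1\subset\operatorname{int}K_2$. We first choose a small $\delta>0$ and then a large $N$. Constants in $O(\cdot)$ depend on neither.

*Step 1: a loop with mean $f_y$.* Take a polynomial $h_1$ with $|h-h_1|\le\delta^2$ on $K_2$. The entire function $q=f_ye^{-h_1}-1$ is $O(\delta^2)$ on $K_2$. For $\omega\in\mathbb C^*$ define
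$$\Gamma(y,w,\omega)=\Big(1+\frac\delta\omega\Big)\exp\Big(h_1+\frac{q\,\omega}{\delta}\Big).$$
Its constant Laurent coefficient in $\omega$ is $e^{h_1}(1+q)=f_y$, on all of $\mathbb C^n$. Hence there are holomorphic functions $\Phi,\Psi$ on $\mathbb C^n\times\mathbb C^*$, with zero constant Laurent coefficients, such that
$$\omega\Phi_\omega=\Gamma-f_y,\qquad \omega\Psi_\omega=\Phi_y .$$
On $K_2\times\{e^{-3}\le|\omega|\le e^3\}$ we have $\Gamma-f_y=O(\delta)$. Since $\Phi$ has mean zero on each circle, $\Phi=O(\delta)$ there too.

*Step 2: corrugation.* Define the entire function
$$g(y,w)=f(y,w)+\frac1N\Phi(y,w,e^{Ny})-\frac1N\int_0^y\Phi_y(\eta,w,e^{N\eta})\,d\eta ,$$
where $\Phi_y$ is the partial derivative in the first slot. Differentiation gives the exact identity $g_y=\Gamma(y,w,e^{Ny})$. If $\delta e^4<1$, then on the half-space $\mathcal H=\{\operatorname{Re}y>-4/N\}$ we have $g_y=e^\kappa$, where
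$$\kappa=h_1+qe^{Ny}/\delta+\operatorname{Log}(1+\delta e^{-Ny}).$$
The pair $(g,\kappa)$ is approximable on $\mathcal H$. Indeed, take polynomials $\kappa_i\to\kappa$ on this convex set, and use the functions $g(0,w)+\int_0^ye^{\kappa_i(\eta,w)}d\eta$.

The integral in the definition of $g$ equals
$$\frac1N\Big(\Psi(y,w,e^{Ny})-\Psi(0,w,1)-\int_0^y\Psi_y(\eta,w,e^{N\eta})\,d\eta\Big).$$
Integrate along the segment $[0,y]$. On $K_2\cap\{|\operatorname{Re}y|\le3/N\}$ the expression in parentheses is then bounded independently of $N$. The bound may depend on $\delta$ and $h_1$, but these are already fixed. Thus for large $N$,
$$g-f=O(\delta/N),\qquad \kappa-h=O(\delta)\qquad\text{on }K_2\cap\{|\operatorname{Re}y|\le3/N\}.\tag{2.2}$$

*Step 3: removing the error.* Let $\Omega=\operatorname{int}K_1\cap\{|\operatorname{Re}y|<2/N\}$. This is the interior of a polynomially convex compact set. By translation invariance of hulls, it contains the polynomial hull of each of its compact subsets. So polynomials are dense in $\mathcal O(\Omega)$.

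For large $N$, $(y,w)\in\Omega$ and $|\xi|\le1/N$, estimate (2.2) gives $\kappa(y+\xi,w)=h(y,w)+O(\delta)$. Therefore the map
$$\xi\mapsto\xi-\frac{g(y+\xi,w)-f(y,w)}{f_y(y,w)}$$
has derivative $O(\delta)$, and its value at $0$ is $O(\delta/N)$. For small $\delta$ it is a contraction of the disc $|\xi|\le1/N$. Its fixed point $\psi(y,w)$ is holomorphic on $\Omega$ and satisfies
$$g(y+\psi,w)=f(y,w),\qquad\psi=O(\delta/N),\qquad\psi_y=O(\delta).$$
The last estimate follows by differentiating the first identity.

By Lemma 2.1 with $r=1/N$, the pair $(g,\kappa)\circ(y+\psi,\operatorname{Log}(1+\psi_y))$ is approximable on $\Omega_{1/N}$. Its first component is $f$. Its second is a logarithm of $f_y$ within $O(\delta)$ of $h$, so it equals $h$. For large $N$, the open set $\Omega_{1/N}$ contains $K\cap\{\operatorname{Re}y=0\}$. ∎

The neighbourhood obtained is thin. What matters is that it does not depend on the accuracy of the approximation.

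## 3. Gluing by exact discrete steps

In Sections 3 and 4, fix a holomorphic vector field $W$ and holomorphic functions $m,k$ on a Stein manifold $X$. Put
$$Du=Wu+mu+k .$$
A **$D$-solution** is a pair $(u,\lambda)$ of holomorphic functions with $Du=e^\lambda$. Approximating it on a compact set means approximating $u$, $du$ and $\lambda$ uniformly there.

Let $\varphi_s$ be the local flow of $W$ in complex time. Put $\mu_s(x)=\exp\int_0^sm(\varphi_rx)\,dr$ and
$$T_su(x)=\mu_s(x)\,u(\varphi_sx)+\int_0^s\mu_r(x)\,k(\varphi_rx)\,dr .$$
This is the exact discrete step of the Herglotz equation $\dot z=-mz-k$ that carries the value $u(\varphi_sx)$ back to $x$.

Since $W\mu_s=\mu_s(m\circ\varphi_s-m)$, every holomorphic function $v$ satisfies $(W+m)(\mu_s\,v\circ\varphi_s)=\partial_s(\mu_s\,v\circ\varphi_s)$. Consequently
$$D(T_su)=\partial_sT_su=\mu_s\cdot(Du)\circ\varphi_s .\tag{3.1}$$
For a $C^1$-small holomorphic function $a$, define $T_au$, $\mu_a$ and $\varphi_a$ by substituting $s=a(x)$ at the point $x$. By (3.1),
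$$D(T_au)=(1+Wa)\,\mu_a\cdot(Du)\circ\varphi_a .$$
Thus $T_a$ acts on $D$-solutions:
$$T_a(u,\lambda)=\Big(T_au,\ \lambda\circ\varphi_a+\int_0^am\circ\varphi_r\,dr+\operatorname{Log}(1+Wa)\Big).$$
The required smallness of $a$ depends on the domains involved, but not on the size of $(u,\lambda)$.

**Lemma 3.1.** *Let $A,B$ be compact, with $A\cup B$ $\mathcal O(X)$-convex. Let $(u,\lambda)$ be a $D$-solution near $A$, and let $v_j$ be holomorphic on a fixed neighbourhood of $B$. Suppose that, on a fixed neighbourhood of $A\cap B$, we have $Dv_j=e^{\lambda_j}$ and $(v_j,\lambda_j)\to(u,\lambda)$ uniformly.*

*Then there are neighbourhoods $A'\supset A$, $B'\supset B$ and functions $a_j\in\mathcal O(A')$, $b_j\in\mathcal O(B')$, tending to zero in $C^1$, such that for large $j$*
$$T_{a_j}(u,\lambda)=T_{b_j}(v_j,\lambda_j)\quad\text{on }A'\cap B'.$$
*In particular, if the $(v_j,\lambda_j)$ are $D$-solutions on a fixed neighbourhood of $B$, then $(u,\lambda)$ can be approximated on $A$ by $D$-solutions near $A\cup B$.*

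*Proof.* Choose neighbourhoods $A_0\supset A$ and $B_0\supset B$, relatively compact in the domains of $u$ and $v_j$ respectively. Take them so small that $\overline{A_0}\cap\overline{B_0}$ lies in the open set where convergence holds. Choose a smoothly bounded strongly pseudoconvex $\Omega$ with $A\cup B\subset\Omega\Subset A_0\cup B_0$. Put $\Omega_A=\Omega\cap A_0$, $\Omega_B=\Omega\cap B_0$ and $\Omega_C=\Omega_A\cap\Omega_B$.

Let $\chi_A,\chi_B$ be a partition of unity near $\overline\Omega$ subordinate to $A_0,B_0$, and let $R$ be the operator of (S2). For $c\in H^\infty(\Omega_C)$ put
$$\mathcal Ac=\chi_Bc-R(c\,\bar\partial\chi_B),\qquad \mathcal Bc=-\chi_Ac-R(c\,\bar\partial\chi_B),$$
extending the products by zero. These are bounded linear operators into $H^\infty(\Omega_A)$ and $H^\infty(\Omega_B)$, and $\mathcal Ac-\mathcal Bc=c$.

By (3.1), $\partial_sT_su|_{s=0}=e^\lambda\ne0$. The inverse function theorem gives $r_0>0$ and, for large $j$, holomorphic functions $\gamma_j$ on $\Omega_C\times\{|r|<r_0\}$, tending uniformly to zero, such that
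$$T_{r+\gamma_j(x,r)}u(x)=T_rv_j(x).$$
By Cauchy's estimate in $r$, the map $c\mapsto\gamma_j(\cdot,\mathcal Bc)$ is a contraction of a fixed small ball of $H^\infty(\Omega_C)$ for large $j$. Its fixed point $c_j$ tends to zero.

Put $a_j=\mathcal Ac_j$ and $b_j=\mathcal Bc_j$. Then $a_j=b_j+\gamma_j(\cdot,b_j)$, so $T_{a_j}u=T_{b_j}v_j$ on $\Omega_C$. On neighbourhoods $A'\Subset\Omega_A$ and $B'\Subset\Omega_B$, the convergence $a_j,b_j\to0$ holds in $C^1$. On $A'\cap B'$ the two second components have the same exponential and both tend uniformly to $\lambda$. They therefore agree for large $j$. ∎

## 4. A Runge theorem for $Du=e^\lambda$

A **leaf chart** is a simply connected Stein open set $U\subset X$ with holomorphic coordinates $(y,w)$ such that:

- polynomials in $(y,w)$ are dense in $\mathcal O(U)$;
- there are $z_0,z_1,\kappa_0\in\mathcal O(U)$, with $z_1$ nowhere zero, such that $D(z_0+z_1f)=e^{\kappa_0}f_y$ for every local holomorphic function $f$.

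In a leaf chart, pairs $(f,h)$ correspond bijectively to $D$-solutions $(z_0+z_1f,\ \kappa_0+h)$. In particular, every entire pair gives a $D$-solution on all of $U$.

**Lemma 4.1 (crossing one face).** *Let $U$ be a leaf chart, $t=\operatorname{Re}y$, and $V\Subset U$ an open set. Let $G$ be compact and $\mathcal O(X)$-convex, with $t<0$ on $G\cap\partial V$. Put*
$$A=G\setminus\{x\in V:t(x)>0\}.$$
*Then $A$ is $\mathcal O(X)$-convex. Every $D$-solution near $A$ can be approximated on $G\setminus V$ by $D$-solutions near $G$.*

*Proof.* The function equal to $\max(t,0)$ on $V$ and to $0$ elsewhere is plurisubharmonic near $G$. Its zero set in $G$ is $A$. By (S1), applied in a Stein Runge neighbourhood of $G$, the set $A$ is $\mathcal O(X)$-convex.

Let $S=G\cap V\cap\{t=0\}$, a compact set. If $S$ is empty, then $G\setminus A$ is compact and disjoint from $A$, and we use any entire pair near it. So assume $S\ne\emptyset$.

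The $\mathcal O(U)$-hull of $S$ lies in $G\cap\{t=0\}$, which misses $\partial V$. Thus $S$ is open and closed in its hull. By Oka–Weil it equals its hull. By (S1), $S$ is polynomially convex in the coordinates $(y,w)$.

*First gluing.* Near $S$, the given $D$-solution $(u,\lambda)$ corresponds to a pair $(f,h)$. Choose a polynomially convex compact neighbourhood $K_0$ of $S$ in its domain. By Oka–Weil there are polynomials $f_j$ such that, on a fixed neighbourhood of $K_0$, we have $\partial_yf_j=e^{h_j}$ and $(f_j,h_j)\to(f,h)$.

For $\eta>0$ put
$$A_1=G\setminus\{x\in V:t>\eta\},\qquad B_1=\{x\in G\cap V:t\ge-\eta\}.$$
Choose $\eta$ so small that $B_1$ is compact, $(u,\lambda)$ is defined near $A_1$, and $A_1\cap B_1\subset\operatorname{int}K_0$. Apply Lemma 3.1 with $v_j=z_0+z_1f_j$ and $\lambda_j=\kappa_0+h_j$.

Fix a large $j$, and write $a=a_j$, $b=b_j$. Then $T_a(u,\lambda)$ is as close to $(u,\lambda)$ on $A_1$ as we wish, and
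$$T_a(u,\lambda)=T_b(v_j,\lambda_j)\quad\text{near }A_1\cap B_1.\tag{4.1}$$
We may also assume that $\varphi_b(B_1)\subset U$, that $\varphi_b(A_1\cap B_1)\subset K_0$, and that $\tilde t=t\circ\varphi_b$ satisfies $|\tilde t-t|<\eta$ on $B_1$.

*Second gluing.* Cut $G$ along the displaced face:
$$A_2=G\setminus\{x\in B_1:\tilde t>0\},\qquad B_2=\{x\in B_1:\tilde t\ge0\}.$$
These sets are compact, their union is $G$, and $G\setminus V\subset A_2\subset A_1$. Moreover,
$$\varphi_b(A_2\cap B_2)\subset K_0\cap\{\operatorname{Re}y=0\}.$$
Since $f_j$ is entire, Lemma 2.2 gives entire pairs that converge to $(f_j,h_j)$ on a fixed neighbourhood of $K_0\cap\{\operatorname{Re}y=0\}$.

Apply $T_b$ to the corresponding $D$-solutions on $U$. We obtain $D$-solutions on a fixed neighbourhood of $B_2$. By (4.1), they converge to $T_a(u,\lambda)$ on a fixed neighbourhood of $A_2\cap B_2$. The last assertion of Lemma 3.1 completes the proof. ∎

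**Theorem 4.2.** *Let $K\subset L$ be compact $\mathcal O(X)$-convex sets, and suppose $W$ has no zeros in $L\setminus K$. Every $D$-solution near $K$ can be approximated on $K$ by $D$-solutions near $L$.*

*Proof.* Let the given $D$-solution be defined on an open set $O\supset K$. Choose a strictly plurisubharmonic $\rho$ with $\rho<0$ on $K$ and $\rho>0$ off $O$. Put $Y=L\cap\{\rho\ge0\}$. If $Y$ is empty there is nothing to prove.

*Step 1: two leaf charts at each point.* Fix $p\in Y$. Take a coordinate polydisc $U_p$ about $p$, disjoint from $K$, with coordinates $(\zeta,w)$ in which $W=\partial_\zeta$. Solving linear ordinary differential equations gives $z_0,z_1\in\mathcal O(U_p)$ with $Dz_0=0$, $Wz_1+mz_1=0$, and $z_1$ nowhere zero. Then $D(z_0+z_1f)=z_1Wf$.

The Taylor expansion of $\rho$ gives a holomorphic quadratic polynomial $\ell$ with $\operatorname{Re}\ell(p)=\rho(p)$ and $\rho\ge\operatorname{Re}\ell+c|x-p|^2$ near $p$, for some $c>0$. After decreasing $c$, we may perturb the coefficient of $\zeta^2$ so that it is nonzero. Add a small positive constant to $\ell$. We obtain a ball $V_p\Subset U_p$ about $p$ such that
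$$\operatorname{Re}\ell(p)>\rho(p),\qquad\operatorname{Re}\ell<\rho\ \text{ on }\partial V_p .$$

Complete the square, replacing $\zeta$ by an affine function of $(\zeta,w)$. Now $\ell=\zeta^2+q(w)$ with $q$ a polynomial. The set $U_p$ is still convex, and $W$ is a nonzero constant multiple of $\partial_\zeta$.

Choose $\epsilon>0$ so small that $\operatorname{Re}(\ell\pm2\epsilon\zeta)<\rho$ on $\partial V_p$. Define
$$y^\pm=\ell\pm2\epsilon\zeta,\qquad U_p^\pm=U_p\cap\{\pm\operatorname{Re}\zeta>-\epsilon\},\qquad V_p^\pm=V_p\cap\{\pm\operatorname{Re}\zeta>-\epsilon/2\},$$
discarding a sign if $V_p^\pm$ is empty. On $U_p^\pm$ we have
$$\epsilon\pm\zeta=\sqrt{y^\pm-q(w)+\epsilon^2},$$
with the principal square root. So $(y^\pm,w)$ are coordinates there.

By Runge's theorem on the slit plane, $\zeta$ is a locally uniform limit of polynomials in $(y^\pm,w)$. Since $U_p^\pm$ is convex in $(\zeta,w)$, these polynomials are dense in $\mathcal O(U_p^\pm)$. Finally, $z_1Wy^\pm$ has no zeros on $U_p^\pm$, so it has a holomorphic logarithm. Thus $U_p^\pm$ is a leaf chart.

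*Step 2: a finite family.* Finitely many of the open sets $\{x\in V_p:\operatorname{Re}\ell>\rho\}$ cover $Y$. List the corresponding triples $(U_p^\pm,V_p^\pm,\operatorname{Re}y^\pm)$ as $(U_j,V_j,t_j)$, $1\le j\le N$. Choosing the sign so that $\pm\operatorname{Re}\zeta(x)\ge0$, we see that
$$\text{every }x\in Y\text{ lies in some }V_i\text{ with }t_i(x)>\rho(x).\tag{4.2}$$
We claim that, for some $\eta>0$,
$$x\in L\cap\partial V_j,\ \ t_j(x)\ge0\quad\Longrightarrow\quad x\in V_i\text{ and }t_i(x)>t_j(x)+2\eta\text{ for some }i.\tag{4.3}$$
By compactness, it suffices to find $i$ with $x\in V_i$ and $t_i(x)>t_j(x)$. Write $V_j=V_p^\pm$.

- If $x\in\partial V_p$, then $\rho(x)>t_j(x)\ge0$, and (4.2) applies.
- Otherwise $x\in V_p$ and $\pm\operatorname{Re}\zeta(x)=-\epsilon/2$. Then $x\in V_p^\mp$ and $\operatorname{Re}y^\mp(x)=t_j(x)+2\epsilon^2$.

This proves (4.3).

*Step 3: moving the faces.* For $c\in[0,\infty)^N$ put
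$$G(c)=L\setminus\bigcup_j\{x\in V_j:t_j(x)>c_j\}.$$
These sets contain $K$, and $G(0)\subset O$ by (4.2). Starting from $c=0$, raise the entries by $\eta$, one at a time and cyclically. Any two entries always differ by at most $\eta$. After finitely many steps $G(c)=L$.

Consider a step from $c$ to $c'$ that raises $c_j$. We check that $t_j<c_j$ on $G(c')\cap\partial V_j$. This is clear where $t_j<0$. At any other point, (4.3) gives
$$t_j<t_i-2\eta\le c_i'-2\eta\le c_j .$$
Also $G(c)=G(c')\setminus\{x\in V_j:t_j>c_j\}$. So each step is of the kind treated in Lemma 4.1, with the coordinate $y$ translated by $c_j$.

Going backwards from $L$, that lemma shows that all the sets in the sequence are $\mathcal O(X)$-convex. Going forwards from $G(0)$, it produces $D$-solutions near each of them. Since $K$ misses every $V_j$, the total change on $K$ is as small as we wish. ∎

## 5. Proof of Theorem A

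**Proposition 5.1.** *Let $K\subset L$ be compact and $\mathcal O(X)$-convex, and let $u\in\mathcal O(X)^M$. Let $F$ be a continuous section of $\mathcal R$ over $L$ that equals $j^1u$ on $K$. Then $F$ is homotopic in $\mathcal R$ over $L$ to $j^1\tilde u$ for some $\tilde u\in\mathcal O(X)^M$. The homotopy can be made arbitrarily small on $K$.*

*Proof. Step 1: making the formal solution holomorphic.* Extend $F$ to a section of $\mathcal R$ over a Stein neighbourhood $X'$ of $L$. Using a cutoff, deform it rel $K$ so that it equals $j^1u$ near $K$.

Let $e$ be a holomorphic section of one summand of $J^{\oplus M}$. By multi-affinity, $P(\xi+re)=P(\xi)+r\,c(\xi)$ for a holomorphic function $c$. The vertical vector field $Pe$ therefore has the complete flow
$$\xi\mapsto\xi+P(\xi)\Big(\int_0^s\exp(r\,c(\xi))\,dr\Big)e .$$
This flow multiplies $P$ by $\exp(s\,c(\xi))$, so it preserves $\mathcal R$. Finitely many such fields span the vertical tangent bundle of $\mathcal R$.

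Fix a small $\delta>0$ and apply (S3) with a slightly larger compact set in place of $K$. This deforms $F$, by less than $\delta$ on $K$, to a holomorphic section $(v_i,\theta_i)_{i=1}^M$ of $\mathcal R$ over $X'$. By Cauchy's estimates we may also require $|dv_i-\theta_i|<\delta$ on $K$ for every $i$.

*Step 2: replacing one component by a jet.* We treat $i=1,\dots,M$ in turn, shrinking $X'$ around $L$ after each step. Each step will change only the $i$-th component, and by less than $2\delta$ on $K$.

Let $\sigma$ be the value of $P$ on the current holomorphic section. Freeze all components except the $i$-th. Then
$$\sigma^{-1}P(\dots,(z,\theta),\dots)=\theta(W)+mz+k$$
with $W,m,k$ holomorphic on $X'$. The associated operator satisfies
$$Dv_i=1+(dv_i-\theta_i)(W).$$
On $K$ the current section is close to $j^1u$, so $W$ is bounded there independently of small $\delta$. Hence, for small $\delta$, we have $|Dv_i-1|<1/10$ on
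$$K^*=K\cup(L\cap\{W=0\}).$$

The set $K^*$ is $\mathcal O(X')$-convex. Indeed, let $x\in L\setminus K^*$. Choose $g\in\mathcal O(X')$ vanishing on $\{W=0\}$ with $g(x)=1$, and $f\in\mathcal O(X')$ with $f(x)=1$ and $|f|<1$ on $K$. Then $gf^N$ separates $x$ from $K^*$ for large $N$.

Apply Theorem 4.2 to $(v_i,\operatorname{Log}Dv_i)$ and the sets $K^*\subset L$. We get a $D$-solution $(\tilde u_i,\lambda)$ near $L$ with $|j^1\tilde u_i-j^1v_i|<\delta$ and $|\lambda|<1/4$ on $K^*$.

Choose a continuous $\chi:L\to[0,1]$ that vanishes near $K^*$ and equals $1$ where $|\lambda|\ge1/2$. Choose a continuous $(1,0)$-form $\nu$ on $\{W\ne0\}$ with $\nu(W)=1$. For $0\le\tau\le1$, replace the $i$-th component by
$$(1-\tau)(v_i,\theta_i)+\tau\,j^1\tilde u_i+\chi\cdot\big(e^{\tau\lambda}-1+\tau-\tau e^\lambda\big)\,(0,\nu).$$
This path joins $(v_i,\theta_i)$ to $j^1\tilde u_i$ and moves by less than $2\delta$ on $K$. Along it,
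$$P/\sigma=(1-\chi)(1-\tau+\tau e^\lambda)+\chi e^{\tau\lambda}.$$
This is nonzero where $\chi=1$. Elsewhere $|\lambda|<1/2$, and it has positive real part.

After $M$ steps the section is the jet of a holomorphic map near $L$. Oka–Weil approximation and a short linear homotopy make this map holomorphic on $X$. ∎

**Proof of Theorem A.** Let $L\supset K$ be compact and $\mathcal O(X)$-convex. We first deform $(F,u)$ so that the hypothesis holds with $L$ in place of $K$.

In $X\times\mathbb C^d$ put
$$L'=L\times\Pi,\qquad K'=(K\times\Pi)\cup(L\times Q).$$
Compact subsets of $\mathbb R^d$ are polynomially convex, so $L'$ is holomorphically convex. So is $K'$. To see this, let $(x,p)\in L'\setminus K'$. Choose $f\in\mathcal O(X)$ with $f(x)=1$ and $|f|<1/2$ on $K$. Choose a polynomial $g$ with $g(p)=1$, $|g|<2$ on $\Pi$, and $g$ sufficiently small on $Q$. Then $fg$ separates $(x,p)$ from $K'$.

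Write $j^1_X$ for the jet in the $X$ variables. A partition of unity on $\Pi$ and the Weierstrass theorem give $\hat u\in\mathcal O(X\times\mathbb C^d)^M$ with $j^1_X\hat u$ close to $j^1_Xu$ on $L'$. Deform $F$ linearly over $L'$ to $F+j^1_X\hat u-j_X^1u$, which equals $j^1_X\hat u$ on $K'$.

Regard $P$ as a multi-affine function over $X\times\mathbb C^d$ that ignores derivatives in $p$. Complete the formal solution by the $p$-derivatives of $\hat u$, apply Proposition 5.1, and discard those components again. For any $\delta>0$ we obtain a homotopy $G_\tau$ in $\mathcal R$ over $L'$ from $F$ to $j^1_Xv$, with $v\in\mathcal O(X\times\mathbb C^d)^M$ and $|G_\tau-F|<\delta$ on $K'$.

Choose a neighbourhood $\mathcal N$ of $Q$ in $\Pi$ such that $|G_\tau-F|<\delta$ and $|j^1_Xu-F|<\delta$ on $L\times\mathcal N$. Let $\chi:\Pi\to[0,1]$ be continuous, zero on $Q$, and equal to $1$ off $\mathcal N$. For small $\delta$, the homotopy
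$$F+\chi\,(G_\tau-F)+\tau(1-\chi)(j^1_Xu-F)$$
lies in $\mathcal R$ over $L'$. It is fixed over $Q$ and is within $\delta$ of $F$ on $K\times\Pi$. It ends at $j_X^1u'$, where $u'=\chi v+(1-\chi)u$.

By Tietze's theorem, extend it to a homotopy of sections of $J^{\oplus M}$ over $X\times\Pi$ that starts at $F$ and is fixed on $X\times Q$. The extension lies in $\mathcal R$ over a neighbourhood of $L'\cup(X\times Q)$. Multiplying $\tau$ by a cutoff supported in that neighbourhood makes it lie in $\mathcal R$ everywhere. This completes the step from $K$ to $L$.

Repeat this step along an exhaustion $K=K_0\subset K_1\subset\cdots$ of $X$ by compact $\mathcal O(X)$-convex sets. Choose the errors on $K_j\times\Pi$ with sum less than $\varepsilon$, and decreasing fast enough that the limit stays in the open set $\mathcal R$ over each $K_j\times\Pi$. The holomorphic families and the concatenated homotopies then converge locally uniformly. Their limits have the required properties.

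For the last assertion, take $K=\emptyset$, let $\Pi$ be a closed ball of any dimension $d\geq0$, and let $Q$ be its boundary. A family of solutions over $Q$ extends by radial scaling to a family in $\mathcal O(X)^M$ over $\Pi$. So the first assertion applies, and it gives the weak homotopy equivalence. ∎

## 6. Proofs of the corollaries

We use two observations. First, $P$ may take values in a holomorphic line bundle. A formal solution trivializes that bundle topologically, hence holomorphically by Oka's theorem. If there is no formal solution, there is nothing to prove.

Second, let $X=\mathbb C^n$, let $P$ have constant coefficients, and let $K$ be compact and convex. Then:

**(R)** *Solutions near $K$ can be approximated in $C^1(K)$ by entire solutions, also in continuous families with compact Hausdorff parameter space.*

Indeed, by a partition of unity and Oka–Weil, the family can be approximated in $C^1(K)$ by $u_p=\sum_{i=1}^dp_iu^{(i)}$. Here the $u^{(i)}$ are polynomial maps, and $p$ is a continuous function of the parameter, with compact image $\Pi\subset\mathbb R^d$. Let $r:\mathbb C^n\to K$ be a continuous retraction. In the standard trivialization, $F_p(x)=(j^1u_p)(r(x))$ is a formal solution equal to $j^1u_p$ on $K$. Theorem A gives (R).

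**Proof of Corollary B.** The function $P=\theta_1\wedge\dots\wedge\theta_n$ is multi-affine. Its solutions are the immersions $X\to\mathbb C^n$. Its formal solutions are coframes together with arbitrary continuous maps $X\to\mathbb C^n$. So Theorem A gives (1), and (R) gives (2).

For (3), choose a continuous section $W_0$ of $\ker df$ with $\theta(W_0)=1$. By the Oka–Grauert principle, there is a homotopy $W_\tau$ of nowhere zero sections of $\ker df$ with $W_1$ holomorphic. Choose $(1,0)$-forms $\nu_\tau$, depending continuously on $\tau$, with $\nu_\tau(W_\tau)=1$. Put
$$\theta^\tau=\theta+(1-\theta(W_\tau))\nu_\tau .$$
Then $\theta^0=\theta$ and $\theta^\tau(W_\tau)=1$. Theorem A for $P(z,\vartheta)=\vartheta(W_1)$ deforms $\theta^1$ to some $dg$, through forms that do not vanish on $W_1$. Every form in these homotopies is nowhere zero on $\ker df$, as required. ∎

**Proof of Corollary C.** Choose finitely many sections $s_i=\sigma_i\,dt_i$ that span $T^*X\otimes\Lambda$ at every point, with $\sigma_i\in H^0(X,\Lambda)$ and $t_i\in\mathcal O(X)$. In a local trivialization of $\Lambda$, associate to $(z_i,\theta_i)_i$ the forms
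$$\alpha=\sum z_i\sigma_i\,dt_i,\qquad\beta=\sum(\sigma_i\theta_i+z_i\,d\sigma_i)\wedge dt_i .$$
Then $\alpha$, $\beta|_{\ker\alpha}$ and $P=\alpha\wedge\beta^n$ are globally defined. On a jet $j^1u$ we have $\beta=d\alpha$. Every term containing $z_i$ or $\theta_i$ contains $dt_i$. Since $dt_i\wedge dt_i=0$, the function $P$ is multi-affine.

The map $u\mapsto\sum u_is_i$ from solutions to contact forms has convex fibres. It has a continuous section, because the bundle surjection $\mathcal O^M\to T^*X\otimes\Lambda$ splits holomorphically. It is therefore a homotopy equivalence.

Likewise, $(z_i,\theta_i)_i\mapsto(\alpha,\beta|_{\ker\alpha})$ makes $\mathcal R$ a bundle of affine spaces over the bundle of formal contact structures. It therefore induces a homotopy equivalence on continuous sections. Theorem A now gives the first assertion.

A Stein threefold has a formal contact structure exactly when $c_1(X)$ is divisible by $2$ [F3, §1]. This gives the second assertion. The approximation statement is (R), with $s_i=dx_i$. ∎

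**Proof of Corollary D.** Let $\dim X=2n$. On a Stein manifold, every class in $H^2(X;\mathbb C)$ contains a closed holomorphic form $\omega_0$. Choose $t_1,\dots,t_M\in\mathcal O(X)$ whose differentials span $T^*X$. The function
$$P=\Big(\omega_0+\sum\theta_i\wedge dt_i\Big)^n$$
is multi-affine. Every continuous $(2,0)$-form can be written as $\omega_0+\sum\theta_i\wedge dt_i$ with continuous $\theta_i$. If the form is nondegenerate, Theorem A deforms it through nondegenerate forms to $\omega_0+d\big(\sum u_i\,dt_i\big)$, with the $u_i$ holomorphic. ∎

**Remark.** It is not enough that $P$ be affine in the derivatives alone. Take $P=uu'-1$ on $\mathbb C$. Clunie [C] proved that $uu'$ takes the value $1$ for every transcendental entire $u$, and the same is clear for nonconstant polynomials. So every entire solution is constant, and Runge approximation fails.

## References

- [ADGWX] S. An, Y.-H. Du, B. Guo, P.-C. Wang, S.-Y. Xie, *Local characterizations of Oka manifolds*, arXiv:2610.10475.
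- [AL] E. Andersén, L. Lempert, *On the group of holomorphic automorphisms of $\mathbb C^n$*, Invent. Math. 110 (1992).
- [AMLL] A. Anahory Simoes, D. Martín de Diego, M. Lainz Valcázar, M. de León, *On the geometry of discrete contact mechanics*, arXiv preprint, March 2020.
- [BN] S. Bell, R. Narasimhan, *Proper holomorphic mappings of complex spaces*, in Encyclopaedia Math. Sci. 69, Springer, 1990.
- [C] J. Clunie, *On a result of Hayman*, J. London Math. Soc. 42 (1967).
- [F1] F. Forstnerič, *Noncritical holomorphic functions on Stein manifolds*, Acta Math. 191 (2003), 143–189.
- [F2] F. Forstnerič, *Stein Manifolds and Holomorphic Mappings*, 2nd ed., Springer, 2017.
- [F3] F. Forstnerič, *H-principle for complex contact structures on Stein manifolds*, arXiv:1810.12943.
- [FR] F. Forstnerič, J.-P. Rosay, *Approximation of biholomorphic mappings by automorphisms of $\mathbb C^n$*, Invent. Math. 112 (1993).
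- [FS] F. Forstnerič, M. Slapar, *Stein structures and holomorphic mappings*, Math. Z. 256 (2007).
- [G1] M. Gromov, *Partial Differential Relations*, Springer, 1986.
- [G2] M. Gromov, *Oka's principle for holomorphic sections of elliptic bundles*, J. Amer. Math. Soc. 2 (1989).
- [GN] R. C. Gunning, R. Narasimhan, *Immersion of open Riemann surfaces*, Math. Ann. 174 (1967).
- [GS] L. Giraldo, G. Sánchez Arellano, *Local h-principles for partial holomorphic relations*, arXiv:2304.07618.
- [H] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.
- [Ke] N. Kerzman, *Hölder and $L^p$ estimates for solutions of $\bar\partial u=f$ in strongly pseudoconvex domains*, Comm. Pure Appl. Math. 24 (1971).
- [Ku] Y. Kusakabe, *Elliptic characterization and localization of Oka manifolds*, Indiana Univ. Math. J. 70 (2021).
- [O] OpenAI, *Every complex K3 surface is Oka*, preprint, 2026.
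- [VBS] M. Vermeeren, A. Bravetti, M. Seri, *Contact variational integrators*, J. Phys. A 52 (2019), 445206.
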